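# Quantitative homogenization of free-discontinuity problems in linear elasticity: Stability and convergence rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic rate of convergence for the homogenization of brittle fracture in linear elasticity, in every dimension. For periodic materials with merely measurable elastic moduli, the minimum of the Griffith energy under Dirichlet conditions on a convex domain differs from its homogenized value by at most $C\varepsilon^\gamma$. The exponent $\gamma>0$ depends only on the dimension and the ellipticity constants, and nothing is assumed on the cracks. The rate follows from a stability theorem which needs no periodicity: the error in the fracture problem is bounded by a power of the errors in the purely elastic and the purely interfacial problems. The core of the proof is a power-law bound for the elastic energy that a minimizer stores near its crack.

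## 1. Introduction

The subject of this work is the minimization of Griffith energies with oscillating coefficients,
$$
\int_\Omega \mathbb C\big(\tfrac x\varepsilon\big)e(u):e(u)\,dx+\int_{J_u} g\big(\tfrac x\varepsilon,\nu_u\big)\,d\mathcal H^{d-1}. \tag{1.1}
$$
Here $u$ is the displacement of a body $\Omega\subset\mathbb R^d$ and $e(u)$ is its symmetric gradient. The jump set $J_u$, with normal $\nu_u$, represents the crack. The tensor $\mathbb C$ describes the elastic response, $g$ the toughness, and $\varepsilon$ the size of the microstructure. The natural energy space is $GSBD^2$ [12]. Homogenization replaces (1.1) by a functional with constant coefficients, and we ask how large the resulting error is.

**State-of-the-art:** For energies depending on the full gradient, $\Gamma$-convergence was established by Braides, Defranceschi and Vitali [4], Giacomini and Ponsiglione [20], and Cagnetti, Dal Maso, Scardia and Zeppieri [7]. These works show that the bulk and surface terms homogenize separately. Friedrich, Perugini and Solombrino [18] treated linear elasticity. They proved compactness and integral representation in every dimension, and homogenization with convergence of minima for $d=2$.

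All these results rest on blow-up at almost every point, which says nothing about the scale at which the two energies decouple. Much quantitative information is available for each term alone: see [22, 2] for the bulk and [5, 11, 3] for interfaces. For the coupled problem we know of no rate, even for scalar displacements in the plane.

A rate requires regularity of minimizers that is uniform in the coefficients. For constant coefficients, density bounds were proved in [14, 9]. Higher integrability is known for the Mumford–Shah functional [15] and for planar Griffith minimizers [17], and uniform rectifiability in any dimension was obtained in [21]. This theory uses interior regularity of the elastic equilibrium, which fails for measurable $\mathbb C$.

**The present paper:** Our first main result (Theorem 2.2) is a quantitative form of non-interaction. If one material reproduces the elastic energy and the perimeter of another up to an error $\kappa$, then it reproduces the minimal Griffith energy up to an error $\kappa^\gamma$, after a small enlargement of the domain. Our second main result (Corollary 2.3) is the rate $\varepsilon^\gamma$ for (1.1) in every dimension. Along the way we obtain higher integrability of the strain up to the boundary (Theorem 2.4).

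**Proof techniques and challenges:** The Griffith energy is invariant under $u\mapsto r^{-1/2}u(r\,\cdot)$. Bulk and surface energy can therefore interact at every scale, and a pigeonhole argument over scales does not produce a power. We use minimality to obtain a contraction instead, in three steps.

First, we call a ball *regular* if it contains little energy, or if the crack nearly splits it into two halves with very different rigid motions. In such a ball we prove a *linear* estimate (Proposition 5.2): the elastic energy, the holes in the crack and its superfluous parts are all controlled by an $L^q$-norm of the strain with $q<2$. We compare the crack with the boundary of a weighted minimal set. Its John property is a local form of a theorem of David and Semmes [13]. Holes are closed by a level-set estimate (Lemma 4.1). The use of level sets follows the planar piecewise Korn inequalities [16, 19], and the use of crack-free segments follows [8].

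Second, compactness shows that long chains of irregular cubes are rare (Proposition 5.4).

Third, the irregular cubes might carry all the elastic energy, so Gehring's lemma does not apply. We show instead that the geometric mean of the elastic and the total energy contracts along the level sets of a maximal function (Theorem 6.1). This step plays the role of the porosity argument in [15].

Section 2 contains the main results and Section 3 the preliminaries. In Section 4 we construct separating sets, and in Section 5 we study regular balls. The decay estimate is proved in Section 6, the stability theorem in Section 7, and the homogenization result in Section 8.

## 2. Setting of the problem and main results

Let $d\ge2$ and $0<\alpha\le1\le\beta$. We write $\mathcal H=\mathcal H^{d-1}$, $|A|$ for Lebesgue measure, and $\partial^*E$ for the essential boundary. We set
$$
\operatorname{Per}(E;U)=\mathcal H(\partial^*E\cap U),\qquad \operatorname{Per}_g(E;U)=\int_{\partial^*E\cap U}g(x,\nu_E)\,d\mathcal H .
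$$
Cubes are parallel to the axes. A cube $Q$ has center $x_Q$ and side $r_Q$, and $tQ$ is its concentric dilate. A *rigid motion* is an affine map with skew-symmetric gradient.

### 2.1. Stability of minimization problems

A *material* is a pair $M=(\mathbb C,g)$. Here $\mathbb C$ is a measurable field of self-adjoint maps on $\mathbb R^{d\times d}_{\rm sym}$, the function $g\colon\mathbb R^d\times\mathbb R^d\to[0,\infty)$ is continuous, and each $g(x,\cdot)$ is a norm. Writing $\mathbb C[\xi]=\mathbb C\xi:\xi$, we require
$$
\alpha|\xi|^2\le \mathbb C(x)[\xi]\le\beta|\xi|^2,\qquad \alpha|\nu|\le g(x,\nu)\le\beta|\nu|. \tag{2.1}
$$
No estimate below depends on the modulus of continuity of $g$.

Fix $u_0\colon\mathbb R^d\to\mathbb R^d$ with bounded and Lipschitz gradient. For $\Omega$ open, bounded and convex, let
$$
\mathbf m(M,\Omega)=\min\Big\{\int_\Omega\mathbb C[e(u)]\,dx+\int_{J_u}g(x,\nu_u)\,d\mathcal H:\ u\in GSBD^2_{\rm loc}(\mathbb R^d),\ u=u_0\text{ outside }\Omega\Big\}. \tag{2.2}
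$$
Cracks along $\partial\Omega$ are allowed and are paid for. The minimum is attained by the compactness and lower semicontinuity theorems of [10]; see also [18, Section 3.1].

We compare two materials through their elastic and interfacial problems separately. For a cube $Q$, put $Q^\kappa=\{x\in Q:\operatorname{dist}(x,\partial Q)>\kappa\}$.

**Definition 2.1.** For $\kappa\in(0,1)$ we write $M_1\succeq_\kappa M_2$ if the following holds in every cube $Q$ with $r_Q\le1$.

(B) For each $u\in H^1(Q;\mathbb R^d)$ there is $z\in H^1(Q^\kappa;\mathbb R^d)$ with
$$
\int_{Q^\kappa}\big(\mathbb C_2[e(z)]+\kappa^{-1}|z-u|^2\big)\,dx\le(1+\kappa)\int_Q\mathbb C_1[e(u)]\,dx .
$$

(S) For each set $E$ of finite perimeter in $Q$ there is a set $F$ with
$$
\operatorname{Per}_{g_2}(F;Q^\kappa)+\kappa^{-1}|(E\triangle F)\cap Q^\kappa|\le(1+\kappa)\operatorname{Per}_{g_1}(E;Q)+\kappa .
$$

**Theorem 2.2 (Quantitative non-interaction).** *There is $\gamma=\gamma(d,\alpha,\beta)>0$ such that $M_1\succeq_\kappa M_2$ implies*
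$$
\mathbf m(M_2,\Omega+B_{\kappa^\gamma})\le \mathbf m(M_1,\Omega)+C\kappa^\gamma .
$$
*The constant $C$ depends only on $d,\alpha,\beta$, $\|\nabla u_0\|_\infty$ and an upper bound for $\operatorname{diam}\Omega$.*

### 2.2. Homogenization and higher integrability

Let $(\mathbb C,g)$ be $\mathbb Z^d$-periodic in $x$, let $Y=(0,1)^d$, and set $M_\varepsilon=(\mathbb C(\cdot/\varepsilon),g(\cdot/\varepsilon,\cdot))$. The material $M_{\rm hom}$ is given by
$$
\mathbb C_{\rm hom}[\xi]=\min_{\chi\in H^1_{\rm per}}\int_Y\mathbb C[\xi+e(\chi)]\,dy,\qquad g_{\rm hom}(\nu)=\inf_{\psi\in C^\infty_{\rm per}}\int_Yg(y,\nu+\nabla\psi)\,dy .
$$
By [11], $g_{\rm hom}$ is the usual effective surface density.

**Corollary 2.3 (Convergence rate).** *There is $\gamma=\gamma(d,\alpha,\beta)>0$ such that*
$$
|\mathbf m(M_\varepsilon,\Omega)-\mathbf m(M_{\rm hom},\Omega)|\le C\varepsilon^\gamma\qquad\text{for all }\varepsilon\in(0,1),
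$$
*where $C$ depends only on $d,\alpha,\beta,\Omega$ and $u_0$.*

**Theorem 2.4 (Higher integrability).** *There is $p=p(d,\alpha,\beta)>2$ such that every minimizer in (2.2) satisfies $\|e(u)\|_{L^p(\Omega)}\le C$, with $C$ as in Theorem 2.2.*

**Remark 2.5 (Scope of the results).** The exponents come from compactness arguments and are not explicit. Minimizers need not be unique, and we estimate only minimum values. Convexity of $\Omega$ is used to treat the boundary. For non-periodic media, Theorem 2.2 reduces the question of rates to (B) and (S); we verify these conditions only in the periodic case.

## 3. Preliminaries

The notation $a\lesssim b$ hides a constant depending only on $d,\alpha,\beta$, unless stated otherwise. For $BV$ functions and sets of finite perimeter we refer to [1].

### 3.1. Generalized special functions of bounded deformation

Let $v\in GSBD^2$. By slicing [12], for almost every pair $(x,y)$ such that the segment $[x,y]$ misses $J_v$,
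$$
|(v(x)-v(y))\cdot(x-y)|\le|x-y|\int_{[x,y]}|e(v)|\,d\mathcal H^1. \tag{3.1}
$$
We will often use an elementary fact: an affine map bounded by $K$ on a fixed fraction of a ball or cube $B$ is bounded by $CtK$ on $tB$ for $t\ge1$.

**Theorem 3.1 (Korn inequality for small jump sets, [6]).** *Let $D$ be a bounded Lipschitz domain, $1<p<\infty$ and $v\in GSBD^p(D)$. There are a set $\omega\subset D$, a rigid motion $a$, and $\tilde v\in W^{1,p}(D;\mathbb R^d)$ with $\tilde v=v$ in $D\setminus\omega$, such that*
$$
\operatorname{Per}(\omega)\le c\,\mathcal H(J_v),\qquad|\omega|\le c\,\mathcal H(J_v)^{\frac d{d-1}},
$$
$$
\|e(\tilde v)\|_{L^p(D)}+\|\nabla v-\nabla a\|_{L^p(D\setminus\omega)}+(\operatorname{diam}D)^{-1}\|v-a\|_{L^p(D\setminus\omega)}\le c\|e(v)\|_{L^p(D)} .
$$
*The constant $c=c(D,p)$ is invariant under dilations of $D$.*

**Theorem 3.2 (Compactness, [10]).** *Let $\|e(v_n)\|_{L^2(B)}+\mathcal H(J_{v_n})$ be bounded, where $B$ is a ball. Along a subsequence there are a Caccioppoli partition $(D_j)$ of $B$, rigid motions $a^j_n$ and $v\in GSBD^2(B)$ such that $v_n-a^j_n\to v$ a.e. in $D_j$, and $|a_n^i-a_n^j|\to\infty$ a.e. for $i\ne j$.*

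**Proposition 3.3 (Fundamental estimate, [18, Proposition 4.1]).** *Let $A=B_t\setminus\overline B_s$ and $\zeta,K>0$. Let $\mathcal F_n(w,U)=K\int_U|e(w)|^2+\int_{J_w\cap U}g_n(x,\nu_w)\,d\mathcal H$, with $g_n$ as in (2.1). Suppose that $z_n\in GSBD^2(B_t)$ and $v_n\in GSBD^2(A)$ satisfy $z_n-v_n\to0$ in measure on $A$. Then there are $w_n$, equal to $z_n$ in $B_s$ and to $v_n$ near $\partial B_t$, with*
$$
\mathcal F_n(w_n,B_t)\le(1+\zeta)\big(\mathcal F_n(z_n,B_t)+\mathcal F_n(v_n,A)\big)+\zeta+o(1).
$$

The construction in [18] makes $w_n$ a pointwise convex combination of $z_n$ and $v_n$. In particular, $w_n$ vanishes where both of them do.

### 3.2. Quasiminimizers

Let $u$ be a minimizer in (2.2). Set $v=u-u_0$, $J=J_v$, $\tau=1+\|e(u_0)\|_\infty$, and
$$
f=\tau+|e(v)|,\qquad I(A)=\int_Af^2\,dx,\qquad\mu(A)=I(A)+\mathcal H(J\cap A),\qquad G(\Gamma)=\int_\Gamma g(x,\nu_\Gamma)\,d\mathcal H .
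$$
By minimality and (2.1) there is $\Lambda=\Lambda(\alpha,\beta)$ such that
$$
\Lambda^{-1}I(B)+G(J\cap B)\le\Lambda\int_B(\tau+|e(w)|)^2\,dx+G(J_w\cap B) \tag{3.2}
$$
for every ball $B$ and every $w$ that vanishes outside $\Omega$ and equals $v$ outside a compact subset of $B$.

We call $v$ a *quasiminimizer* if it vanishes outside some open convex set $\Omega$ and satisfies (3.2) for some $\tau\in(0,1]$ and some $g$ as in (2.1). The rescaled function
$$
v_{x,r}(y)=r^{-1/2}v(x+ry)
$$
satisfies (3.2) with $\sqrt r\,\tau$ in place of $\tau$, and its measures $I,\mu$ are the rescaled ones multiplied by $r^{1-d}$. So the class of quasiminimizers is invariant under rescalings with $r\le1$. A minimizer becomes a quasiminimizer after rescaling with $r=\tau^{-2}$.

Replacing a quasiminimizer by $0$ in a ball gives
$$
\mu(B_r(x))\lesssim r^{d-1}+r^d. \tag{3.3}
$$
In Sections 4–6, $v$ denotes a quasiminimizer.

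## 4. Two results on separating sets

### 4.1. Level sets of the displacement

The first lemma says that many level sets of $|v-a|$ have their boundary almost inside the crack.

**Lemma 4.1 (Level-set estimate).** *Let $a$ be a rigid motion and $B$ a ball of radius $\rho\le20$. For a.e. $t$ the set $\{|v-a|>t\}$ has finite perimeter in $B$, and*
$$
\int_1^\infty\mathcal H\big((\partial^*\{|v-a|>t\}\cap B)\setminus J\big)\,\frac{dt}t\lesssim\rho^{d-1}.
$$

*Proof.* We use only (3.3). After rescaling we may therefore take $B=B_1$ and $a=0$. It suffices to bound the integral over $(0,\infty)$ with weight $1/(1+t)$.

*Step 1: Good cubes.* Fix a small $\vartheta=\vartheta(d)$, then a large $A$, then a dyadic number $r_0\ll1/A$. We consider dyadic cubes $Q\subset B_2$ of side $r\le r_0$. Call $Q$ *good* if $\mathcal H(J\cap Q)\le\vartheta r^{d-1}$.

For a good cube, let $\omega_Q$ and $a_Q$ be given by Theorem 3.1 with $p=2$, and put $R_Q=\nabla a_Q$. By (3.3),
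$$
|\omega_Q|\lesssim\vartheta|Q|,\qquad\int_{Q\setminus\omega_Q}|v-a_Q|^2\,dx\lesssim r|Q| .
$$
Call $Q$ *open* if $[x,x+Ar\xi]$ misses $J$ for at least a quarter of the pairs $(x,\xi)\in Q\times\mathbb S^{d-1}$. Otherwise call it *enclosed*.

*Step 2: Open cubes have successors.* Let $Q$ be good and open with $r<r_0$, and let $B'=B_{2Ar}(x_Q)$. The segment $[x,y]$ misses $J$ for a fraction at least $2^{-d-2}$ of the pairs $(x,y)\in Q\times B'$. The mean of $\int_{[x,y]}|e(v)|$ over $Q\times B'$ is at most
$$
Cr^{1-d}\int_{B'}|e(v)|\,dx\le C_A\sqrt r .
$$
Discard the pairs with $x\in\omega_Q$ and apply Chebyshev's inequality, (3.1) and Fubini's theorem. We find $c=c(d)>0$ and $Y\subset B'$ with $|Y|\ge c|B'|$ such that, for each $y\in Y$,
$$
|(a_Q(x)-v(y))\cdot(x-y)|\le C_Ar^{3/2}\quad\text{for a fraction at least $c$ of the points }x\in Q .
$$
Since $R_Q$ is skew, $a_Q(x)$ may be replaced here by $a_Q(y)$. Hence $|a_Q-v|\le C_A\sqrt r$ on $Y$.

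Consider now the cubes of side $2r$ that meet $B'$. By (3.3), those which are not good have total volume $\lesssim|B'|/(\vartheta A)$. The exceptional sets of the good ones have total volume $\lesssim\vartheta|B'|$. So for one good cube $Q'$ among them, $(Y\cap Q')\setminus\omega_{Q'}$ fills a fixed fraction of $Q'$. It follows that
$$
|a_Q-a_{Q'}|\le C_A\sqrt r\ \text{ on }B',\qquad|R_Q-R_{Q'}|\le C_Ar^{-1/2}.
$$
We call $Q'$ the successor of $Q$. From now on constants may depend on $A$.

Start from a good cube $Q$ that meets $B_1$ and follow successors. We end at a good cube $T=T(Q)$ which is enclosed or has side $r_0$. Summing geometric series gives
$$
Q\subset CT,\qquad|a_Q-a_T|\lesssim1\text{ on }Q,\qquad|R_Q-R_T|\lesssim r_Q^{-1/2}. \tag{4.1}
$$

*Step 3: Counting enclosed cubes.* Let $L(x,\xi)$ be the length of the maximal segment through $x$ in direction $\xi$ that misses $J$. If $T$ is enclosed, then $L\le2Ar_T$ on at least half of $T\times\mathbb S^{d-1}$. Summing first over the dyadic cubes that contain a given point, we get
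$$
\sum_{T\text{ enclosed}}r_T^{d-1}\lesssim\int_{\mathbb S^{d-1}}\int_{B_2}\frac{\chi_{\{L\le2Ar_0\}}}{L}\,dx\,d\xi\lesssim\mathcal H(J\cap B_3)\lesssim1. \tag{4.2}
$$
For the second inequality, note that on each line a maximal segment contributes at most $1$ and ends at a point of $J\cap B_3$. The area formula bounds the integral of the number of these points.

*Step 4: Estimate of the gradient.* For $x\in B_1$, let $Q(x)$ be the largest good cube containing $x$ such that $x\notin\omega_Q$ and $|v(x)-a_Q(x)|\le1$. At a given scale $r$, the points for which these conditions fail have measure $\lesssim r$, by Theorem 3.1. So $Q(x)$ is defined almost everywhere, and $X_r=\{x:r_{Q(x)}=r\}$ satisfies $|X_r|\lesssim r$.

Let $T=T(Q(x))$. By (4.1), $1+|a_T(x)|\lesssim1+|v(x)|$. Therefore
$$
\int_{B_1}\frac{|\nabla v|}{1+|v|}\,dx\lesssim\sum_r\big(|X_r|^{1/2}+|X_r|r^{-1/2}\big)+\sum_T\int_{CT}\frac{|R_T|}{1+|a_T|}\,dx .
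$$
The largest singular value of a nonzero skew matrix is at least double. Hence $|a_T|\gtrsim|R_T|\operatorname{dist}(\cdot,V)$ for an affine space $V$ of codimension two, and the last integral is $\lesssim r_T^{d-1}$. By (4.2) the right-hand side is bounded.

*Step 5: Conclusion.* Let $\phi=\min\{\log(1+|v|),N\}$. Let $G_r$ be the union of the sets $Q\setminus\omega_Q$ over the good cubes of side $r$. On each of these sets $v$ coincides with a Sobolev function. Thus $\phi\chi_{G_r}\in SBV$, and its jump set is contained in $J\cup\partial^*G_r$.

Each cube $Q$ contributes at most $C\mathcal H(J\cap Q)$ to $\mathcal H(\partial^*G_r)$, and $|B_1\setminus G_r|\to0$. Letting $r\to0$, we obtain $\phi\in BV(B_1)$ and
$$
|D\phi|\le\frac{|\nabla v|}{1+|v|}\,\mathcal L^d+CN\,\mathcal H\llcorner J .
$$
So $|D\phi|(B_1\setminus J)\lesssim1$, uniformly in $N$. The coarea formula concludes the proof. ∎

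### 4.2. Minimal separating sets

Define
$$
\mathcal P(E;U)=G(\partial^*E\cap U)+\mathcal H\big((\partial^*E\cap U)\setminus J\big).
$$
This functional is $L^1$-lower semicontinuous for open $U$; for the second term, approximate $J$ from inside by compact sets. We call $E$ *$J$-minimal* in a ball $B$ if $E\supset\mathbb R^d\setminus\Omega$ and $\mathcal P(E;\overline B)\le\mathcal P(F;\overline B)$ for every $F\supset\mathbb R^d\setminus\Omega$ that equals $E$ outside $B$.

**Lemma 4.2 (John property).** *Let $E$ be $J$-minimal in $B$. Up to null sets, $E\cap B$ and $B\setminus E$ are open and have a common boundary $\Sigma$ in $B$, with $\mathcal H(\Sigma\setminus\partial^*E)=0$. Moreover:*

(i) *If $x\in\Sigma$ and $B_{2r}(x)\subset B$, then $|B_r(x)\cap E|\gtrsim r^d$, $|B_r(x)\setminus E|\gtrsim r^d$, and $\mathcal H(\Sigma\cap B_r(x))$ is comparable to $r^{d-1}$.*

(ii) *There is $L=L(d,\alpha,\beta)$ with the following property. If $r=\operatorname{dist}(x,\Sigma)>0$ and $B_{Lr}(x)\subset B$, then a path in $B_{Lr}(x)\cap\{\operatorname{dist}(\cdot,\Sigma)\ge r/L\}$ joins $x$ to a point at distance $2r$ from $\Sigma$.*

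*Proof.* Let $0\le\varphi\in C_c^\infty(B)$. Compare $E$ with $E\cup\{\varphi>t\}$ and with $E\setminus(\Omega\cap\{\varphi>t\})$, and integrate in $t$. Convexity of $\Omega$ gives $\int_{\partial\Omega}\varphi\,d\mathcal H\le\int_{\mathbb R^d\setminus\Omega}|\nabla\varphi|$. We obtain
$$
|D(\varphi\chi_Z)|(\mathbb R^d)\lesssim\int_Z|\nabla\varphi|\,dx\qquad\text{for }Z=E\text{ and }Z=\mathbb R^d\setminus E. \tag{4.3}
$$
Take radial $\varphi$. The isoperimetric inequality yields $|Z\cap B_r|^{(d-1)/d}\lesssim\frac d{dr}|Z\cap B_r|$, and (4.3) also bounds the perimeter from above. The first assertions and (i) follow in the usual way.

Suppose that (ii) fails for $L=n$, for every $n$. Normalize $x=0$ and $r=1$, and let $Z_n$ be the side containing $0$. By (i), a subsequence converges in $L^1_{\rm loc}$ to an open set $Z$, and the boundaries converge locally in Hausdorff distance to $\Sigma=\partial Z$. Both (4.3) and (i) hold for the limit in all of $\mathbb R^d$.

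Let $U$ be the component of $Z$ containing $0$. Then $\operatorname{dist}(\cdot,\Sigma)\le2$ on $U$, since otherwise the required path would exist for large $n$. By (i), $|U\cap B_R|\lesssim R^{d-1}$ for $R\ge1$.

We claim that $U$ also satisfies (4.3). This gives $|U\cap B_R|\gtrsim R^d$, a contradiction.

The sets $U$ and $U'=Z\setminus U$ have their boundaries in $\Sigma$, so they have locally finite perimeter. Let $\varrho_s$ be a standard mollifier and $\psi_s=(\chi_U*\varrho_s)/(\chi_Z*\varrho_s)$. By (i), the denominator is bounded below near $\overline Z$. Moreover, $\psi_s\to\chi_U$ on $Z$, and
$$
\int_{Z\cap B_R}|\nabla\psi_s|\,dx\lesssim\int_{\partial^*U\cap B_{R+1}}\frac{|U'\cap B_{2s}(y)|}{s^d}\,d\mathcal H(y)+\int_{\partial^*U'\cap B_{R+1}}\frac{|U\cap B_{2s}(y)|}{s^d}\,d\mathcal H(y).
$$
At $\mathcal H$-a.e. point of $\partial^*U$, both $U$ and $Z$ have density $1/2$, so $U'$ has density zero. The same holds with $U$ and $U'$ exchanged. The right-hand side therefore tends to zero. Apply (4.3) to $\varphi\psi_s$ and let $s\to0$ to obtain the claim. ∎

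## 5. Regular balls

For rigid motions $a_\pm$ and a set $E$, write $a_E=a_+\chi_E+a_-\chi_{\mathbb R^d\setminus E}$. Let $q=\frac{2d}{d+1}$, and let $\sigma>0$ be a small constant.

**Definition 5.1.** We say that $v$ is *regular at $(0,1)$* if one of the following holds.

(a) $\mu(B_{10})\le\sigma$. In this case we set $E=\mathbb R^d$ and $\Sigma=\emptyset$.

(b) There are a half-space $H$ with $0\in\partial H$, a set $E$ which is $J$-minimal in $B_{10}$, and rigid motions $a_\pm$, such that $|a_+-a_-|\ge1/\sigma$ on $B_{10}$ and
$$
I(B_{10})+\mathcal H\big((J\triangle\partial^*E)\cap B_{10}\big)+|(E\triangle H)\cap B_{10}|+|\{|v-a_H|>1\}\cap B_{10}|\le\sigma .
$$

We say that $v$ is *regular at $(x,\rho)$* if $v_{x,\rho}$ is regular at $(0,1)$.

### 5.1. A linear estimate

**Proposition 5.2.** *There is $\sigma=\sigma(d,\alpha,\beta)>0$ with the following property. If $v$ is regular at $(0,1)$, then there are rigid motions $b_\pm$ and a set $\omega$ such that $v-b_E$ is bounded on $B_1\setminus\omega$ and*
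$$
I(B_1)+\mathcal H\big((J\triangle\partial^*E)\cap B_1\big)+\operatorname{Per}(\omega)+\int_{B_1\setminus\omega}|v-b_E|^2\,dx\lesssim X:=\|f\|^2_{L^q(B_{10})}.
$$

*Proof.* Let $\pi=\mathcal H\llcorner(J\triangle\Sigma)$ and $\Phi(s)=I(B_s)+\pi(B_s)$, so that $\Phi\le\sigma$. Fix a small $\vartheta$, depending on $L$. Call $x\in B_6$ *dirty* if $\pi(B_r(x))>\vartheta r^{d-1}$ for some $r\le3$, and *clean* otherwise. By Vitali's covering lemma, the dirty points have volume $\lesssim\sigma$. The constants below do not depend on $\sigma$.

*Step 1: Estimate at clean points.* In case (b), Lemma 4.2(i) shows that $E=H$ in $B_9$ outside a slab around $\partial H$ of half-width $\sigma'=C\sigma^{1/d}$. Fix a reference ball on each side of the slab, or a single reference ball in case (a).

Every $x\in B_6\setminus\Sigma$ is joined to the reference ball of its side by a chain of balls in $B_9\setminus\Sigma$ with these properties:

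- the balls shrink to $x$ at one end;
- consecutive balls overlap in a fixed fraction of their volumes;
- there are boundedly many balls of each dyadic size;
- a ball of radius $r$ lies within distance $Cr$ of $x$.

To build the chain, begin with concentric balls. Then apply Lemma 4.2(ii) repeatedly until the distance from $\Sigma$ exceeds $4\sigma'$. This moves the center by at most $CL\sigma'$. The point reached lies outside the slab and on the correct side, and the chain continues in the corresponding half-ball.

If $x$ is clean, each ball of the chain contains crack of area at most $C\vartheta r^{d-1}$. Apply Theorem 3.1 with exponent $q$ in every ball. For small $\vartheta$, the exceptional sets are much smaller than the overlaps. Consecutive rigid motions therefore differ at $x$ by at most $Cr$ times the $L^q$-mean of $|e(v)|$ over the two balls. At the small end, their values at $x$ converge to $v(x)$ for a.e. $x$.

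Let $b_\pm$ be the rigid motions of the reference balls. For a.e. clean $x$ we get
$$
|v(x)-b_E(x)|\lesssim T(x):=\sqrt X+\sum_{k\ge0}2^{-k}\Big(2^{kd}\int_{B_{2^{-k}}(x)}f^q\,dy\Big)^{1/q}.
$$
By (3.3), $T\lesssim1$. By Young's convolution inequality and $d(\frac1q-\frac12)=\frac12$, we have $\|T\|^2_{L^2(B_6)}\lesssim X$. Hence
$$
|v-b_E|\le C_1\ \text{ a.e. on the clean set},\qquad\int_{\{\text{clean}\}}|v-b_E|^2\,dx\lesssim X. \tag{5.1}
$$

If $B_4\not\subset\Omega$, then by convexity $B_6\setminus\Omega$ contains a unit ball. This ball lies in $E$, and $v=0$ there. So $|b_+|\lesssim\sqrt X$ on $B_{10}$, and we may assume $b_+=0$ in (5.1).

In case (b), (5.1) also gives $|b_\pm-a_\pm|\lesssim1$. Thus $|b_+-b_-|\ge1/(2\sigma)$ on $B_{10}$.

*Step 2: Setting up an iteration.* Let $\theta_0\in(0,1)$ be the constant found in (5.5) below; it does not depend on the large number $K$ introduced here. Put
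$$
\theta_1=\frac{1+\theta_0}2,\qquad\Phi_k=\theta_1^k\sigma,\qquad\rho_k=\Big(\frac{\Phi_k}{\vartheta}\Big)^{\frac1{d-1}},\qquad\Delta_k=K\Big(\rho_k+\sqrt{X/\Phi_k}\Big).
$$
Let $t_0=4$ and $t_{k+1}=t_k-\Delta_k$, and let $k_*$ be the first index with $\Phi_k\le K^4X$. Then $\sum_{k<k_*}\Delta_k\lesssim K\sigma^{1/(d-1)}+1/K$. We choose $K$ and then $\sigma$ so that $t_{k_*}\ge3$.

We prove by induction that $\Phi(t_k)\le\Phi_k$ for $k\le k_*$. Suppose this holds up to $k$. We first note that
$$
|x|<t_k-\tfrac K4\rho_k,\quad r\le3,\quad\pi(B_r(x))>\vartheta r^{d-1}\quad\Longrightarrow\quad r\le\rho_k. \tag{5.2}
$$
Indeed, $r\le\rho_0$. If $r\le\rho_j$ with $j<k$, then $B_r(x)\subset B_{t_{j+1}}$, and so $r\le\rho_{j+1}$.

Now let $k<k_*$. Write $t=t_k$, $s=t_{k+1}$, $\Delta=t-s$, and
$$
A=B_t\setminus B_s,\qquad A_0=\overline B_{s+2\Delta/3}\setminus B_{s+\Delta/3}.
$$
By (5.2) and Vitali's lemma, the dirty points of $B_{t-\Delta/4}$ are covered by balls $5B^i$. Here the $B^i=B_{r_i}(x_i)\subset B_t$ are disjoint, $r_i\le\Delta/K$, and $\pi(B^i)>\vartheta r_i^{d-1}$. Let $\omega'$ be the union of the balls $5B^i$ that meet $A_0$. Then $\omega'\subset A$ and $\operatorname{Per}(\omega')\lesssim\pi(A)$.

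*Step 3: A competitor for $v$.* Let $\varphi$ be a cut-off function with $\varphi=1$ on $B_{s+\Delta/3}$, $\varphi=0$ outside $B_{s+2\Delta/3}$, and $|\nabla\varphi|\lesssim1/\Delta$. Set
$$
w=v+\varphi(b_E-v)\ \text{ outside }\omega',\qquad w=0\ \text{ in }\omega'.
$$
This function vanishes outside $\Omega$. Its jump set in $B_t$ is contained in $\Sigma\cup\partial^*\omega'\cup(J\cap A)$. From (3.2), (5.1) and $\tau^2\lesssim X$ we obtain
$$
\Lambda^{-1}I(B_t)+G(J\cap B_t)\le G(\Sigma\cap B_t)+C\mathcal R,\qquad\mathcal R:=\Phi(t)-\Phi(s)+\Delta^{-2}X. \tag{5.3}
$$

*Step 4: A competitor for $E$.* This step is needed only in case (b). For $C_1+1<\ell<1/(4\sigma)$, the set $F_\ell=\{|v-b_+|\le\ell\}$ coincides with $E$ at almost every clean point. It also contains $B_4\setminus\Omega$.

The finite atomic measure $\sum_ir_i^{d-1}\delta_{x_i}$ has zero $(d-1)$-density $\mathcal H$-almost everywhere. Hence $\bigcup_i5B^i$ has Lebesgue density zero at $\mathcal H$-a.e. point outside $\bigcup_i10B^i$. At such points of $B_{s+\Delta/2}$, the essential boundaries of $F_\ell$ and $E$ agree. Moreover, $\mathcal H$-a.e. point of $(\Sigma\cap B_6)\setminus J$ is dirty.

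So, up to a null set, $(\partial^*F_\ell\cap B_{s+\Delta/2})\setminus J$ lies in $\bigcup_i10B^i$. Apply Lemma 4.1 in each of these balls and average over $\ell$ with the measure $d\ell/\ell$. For some $\ell$,
$$
\mathcal H\big((\partial^*F_\ell\cap B_{s+\Delta/2})\setminus J\big)\lesssim\frac1{|\log\sigma|}\sum_ir_i^{d-1}\lesssim\frac{\Phi(t)}{|\log\sigma|}.
$$

Let $F=F_\ell$ in $B_{s+\Delta/2}\setminus\omega'$ and $F=E$ elsewhere. Since $F_\ell=E$ in $A_0\setminus\omega'$,
$$
\mathcal H\big((\partial^*F\cap B_t)\setminus J\big)\lesssim\pi(A)+\frac{\Phi(t)}{|\log\sigma|}.
$$
The $J$-minimality of $E$ gives
$$
G(\Sigma\cap B_t)+\mathcal H\big((\Sigma\cap B_t)\setminus J\big)\le G(J\cap B_t)+C\mathcal R+\frac{C\Phi(t)}{|\log\sigma|}. \tag{5.4}
$$
In case (a) this inequality is trivial.

*Step 5: Conclusion.* Adding (5.3) and (5.4) bounds $I(B_t)$ and $\mathcal H((\Sigma\cap B_t)\setminus J)$. By (5.3) again,
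$$
\alpha\mathcal H\big((J\cap B_t)\setminus\Sigma\big)\le\beta\mathcal H\big((\Sigma\cap B_t)\setminus J\big)+C\mathcal R .
$$
Altogether, $\Phi(t)\lesssim\mathcal R+\Phi(t)/|\log\sigma|$. For small $\sigma$ we absorb the last term and rearrange, which gives
$$
\Phi(s)\le\theta_0\Phi(t)+C\Delta^{-2}X\qquad\text{with }\theta_0<1. \tag{5.5}
$$
Since $\Delta^{-2}X\le K^{-2}\Phi_k$, a large $K$ yields $\Phi(t_{k+1})\le\Phi_{k+1}$. This closes the induction, and $\Phi(t_{k_*})\lesssim X$.

Finally, cover the dirty points of $B_2$ as in Step 2, with $k=k_*$, and let $\omega$ be the union of the covering balls. Then $\operatorname{Per}(\omega)\lesssim\Phi(t_{k_*})\lesssim X$. Together with (5.1), this proves the proposition. ∎

From now on $\sigma$ is fixed.

### 5.2. Irregular cubes are rare

**Lemma 5.3 (Regularity of blow-ups).** *Let $v_n$ be quasiminimizers with $\tau_n\to0$. Assume one of the following.*

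(a) *$v_n-a^n\to0$ in measure on $B_{20}$, for some rigid motions $a^n$.*

(b) *$v_n-a^n_H\to0$ in measure on $B_{20}$, for a half-space $H$ with $0\in\partial H$ and rigid motions $a^n_\pm$ with $\inf_{B_{20}}|a^n_+-a^n_-|\to\infty$.*

*Then $v_n$ is regular at $(0,1)$ for large $n$.*

*Proof.* It suffices to argue along subsequences. In case (a) write $a^n_+=a^n$.

If $B_{15}\not\subset\Omega_n$, then $v_n$ vanishes on a ball of radius $2$ in $B_{20}$. After exchanging $H$ with its complement if necessary, we get $a_+^n\to0$ uniformly on $B_{20}$. We may then take $a^n_+=0$.

In case (b), Lemma 4.1 provides levels $1<\ell_n<\frac12\inf_{B_{20}}|a_+^n-a_-^n|$ such that $F_n=\{|v_n-a_+^n|\le\ell_n\}$ satisfies
$$
\mathcal H\big((\partial^*F_n\cap B_{15})\setminus J_n\big)\to0 .
$$
Moreover, $F_n\to H$ in measure and $F_n\supset B_{15}\setminus\Omega_n$. We add to $F_n$ the complement of $B_{15}$. Let $E_n$ be $J_n$-minimal in $B_{10}$ and equal to $F_n$ outside $B_{10}$. In case (a) take $E_n=F_n=\mathbb R^d$.

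Given $\zeta>0$, use (3.3) to fix an annulus $A=B_t\setminus\overline B_s$, with $10<s<t<15$, such that $\mu_n(A)\le\zeta$ along a subsequence. Let $Z_n$ be either $E_n$ or $F_n$. Join $a^n_{Z_n}$ to $v_n$ by Proposition 3.3 and use the result in (3.2). This gives
$$
\Lambda^{-1}I_n(B_t)+G_n(J_n\cap B_t)\le G_n(\partial^*Z_n\cap B_t)+C\zeta+o(1).
$$
In case (a) this proves the assertion.

In case (b) we also have
$$
\mathcal P_n(E_n;B_t)\le\mathcal P_n(F_n;B_t)\le G_n(J_n\cap B_t)+o(1).
$$
Combining the two displays, we find for both choices of $Z_n$ that
$$
I_n(B_t)+\mathcal H\big((J_n\triangle\partial^*Z_n)\cap B_t\big)\le C\zeta+o(1).
$$
Up to null sets, $\partial^*(E_n\triangle F_n)=\partial^*E_n\triangle\partial^*F_n$. The isoperimetric inequality shows that $|E_n\triangle F_n|$ is small. For small $\zeta$, Definition 5.1(b) holds. ∎

Put $\Theta=500\sqrt d$ and $\hat Q=\Theta Q$. A dyadic cube $Q$ with $r_Q\le1/\Theta$ is called *regular* if $v$ is regular at some $(x,\rho)$ with $3Q\subset B_\rho(x)$ and $\rho\le22\sqrt d\,r_Q$. Then $B_{10\rho}(x)\subset\hat Q$, and Proposition 5.2 gives
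$$
I(3Q)\lesssim|Q|\Big(\frac1{|Q|}\int_{\hat Q}f^q\,dx\Big)^{2/q}. \tag{5.6}
$$
If $Q$ is irregular, Definition 5.1(a) fails at $(x_Q,2\sqrt d\,r_Q)$. Thus
$$
\mu(\hat Q)\ge\mu(B_Q)\ge\sigma r_Q^{d-1},\qquad B_Q:=\overline B_{20\sqrt d\,r_Q}(x_Q). \tag{5.7}
$$

**Proposition 5.4.** *For every $\theta>0$ there is $N=N(\theta,d,\alpha,\beta)$ with the following property. Let $Q$ be a dyadic cube with $r_Q\le1/\Theta$. Consider its descendants $P$ of side $2^{-N}r_Q$ such that $P$, $Q$ and all dyadic cubes between them are irregular. Then*
$$
\sum_Pr_P^{d-1}\le\theta r_Q^{d-1}.
$$

*Proof.* By (5.7) and (3.3), the irregular descendants of a cube $Q'$ in any one generation satisfy $\sum r_P^{d-1}\lesssim r_{Q'}^{d-1}$. It is therefore enough to find $N_0$ such that, for every $Q$, in *some* generation $N\le N_0$ the irregular descendants satisfy $\sum r_P^{d-1}\le\theta r_Q^{d-1}$.

*Step 1: Compactness.* Suppose that this fails, and rescale $Q$ to the unit cube. We get quasiminimizers $v_n$ for which the sum exceeds $\theta$ in all generations up to $n$.

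Pass to a subsequence such that $\mu_n\rightharpoonup\bar\mu$, Theorem 3.2 applies in a large ball, and each dyadic cube is either regular for all large $n$ or irregular for all large $n$. Let $Z_N$ be the union of the balls $B_P$ over the cubes of the latter kind in generation $N$. By (5.7), $\bar\mu(Z_N)\gtrsim\theta$ for all $N$.

By (3.3), $\bar\mu$ vanishes on $\mathcal H$-null sets. We reach a contradiction by showing that $\mathcal H$-a.e. $x$ belongs to only finitely many $Z_N$.

*Step 2: Blow-up of the limit.* Let $v$, $D_j$ and $a_n^j$ be as in Theorem 3.2, and let $\Gamma=J_v\cup\bigcup_j\partial^*D_j$.

After passing to a further subsequence, each difference $a_n^i-a_n^j$, divided by its norm, converges to a nonzero rigid motion. The zero set of such a motion is $\mathcal H$-null. So for $\mathcal H$-a.e. $x$ and all $i\neq j$, we have $|a_n^i-a_n^j|\to\infty$ uniformly near $x$.

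For $\mathcal H$-a.e. $x$ we also have $\rho^{1-d}\int_{B_\rho(x)}|e(v)|^2\to0$, and one of the following alternatives holds.

1. The set $\Gamma$ has zero $(d-1)$-density at $x$, and one piece $D_j$ has density one.
2. The set $\Gamma$ has an approximate tangent plane at $x$, and the two half-balls are asymptotically filled by pieces $D_i$ and $D_j$. If $i=j$, then $x\in J_v$.

In the first case, Theorem 3.1 shows that $v_{x,\rho}$ minus a suitable rigid motion tends to zero in measure on $B_{20}$ as $\rho\to0$.

In the second case, apply Theorem 3.1 to the two parts of $B_{20}$ at distance more than $s$ from the tangent plane, and let $s\to0$ slowly. The same conclusion holds on each half-ball. If $i=j$, the difference of the two rigid motions is $\rho^{-1/2}([v](x)+o(1))$, uniformly on $B_{20}$.

*Step 3: Conclusion.* Suppose that such a point $x$ lies in $B_{P_k}$ for cubes $P_k$ which are irregular for large $n$, with $r_{P_k}\to0$. Put $\rho_k=22\sqrt d\,r_{P_k}$.

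By Step 2, if $n_k\to\infty$ fast enough, the functions $(v_{n_k})_{x,\rho_k}$ satisfy the assumptions of Lemma 5.3. So $v_{n_k}$ is regular at $(x,\rho_k)$ for large $k$. Since $3P_k\subset B_{\rho_k}(x)$, the cube $P_k$ is regular, a contradiction. ∎

## 6. Separation of scales

Define the open sets
$$
U_\lambda=\{M\mu>\lambda\},\qquad M\mu(x)=\sup_{r\le1}r^{-d}\mu(B_r(x)).
$$
They contain the regions of large strain and a neighborhood of the crack.

**Theorem 6.1 (Decay of the elastic energy).** *There are $\eta,\lambda_0>0$, depending only on $d,\alpha,\beta$, such that $I(U_\lambda)\le C\lambda^{-\eta}$ for $\lambda\ge\lambda_0$. The constant $C$ also depends on an upper bound for $\operatorname{diam}\Omega$.*

*Proof.*

*Step 1: Whitney cubes.* Let $\mathcal W_\lambda$ be the family of maximal dyadic cubes with $2\hat Q\subset U_\lambda$. These cubes tile $U_\lambda$, and the cubes $\hat Q$ have bounded overlap. If $\lambda'>\lambda$, each cube of $\mathcal W_{\lambda'}$ lies in a cube of $\mathcal W_\lambda$.

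For $\lambda_0$ large, $Q\in\mathcal W_\lambda$ and $t\ge1$, we have
$$
r_Q\lesssim\lambda^{-1},\qquad\mu(2\hat Q)\lesssim\lambda|Q|,\qquad|U_{t\lambda}\cap\hat Q|\lesssim|Q|/t. \tag{6.1}
$$
Indeed, by (3.3) the supremum in $M\mu$ can exceed $\lambda$ only at radii $r\lesssim1/\lambda$. Vitali's lemma and (3.3) then give the first bound. The second holds because a point outside $U_\lambda$ lies within distance $Cr_Q$ of $Q$. The third is the weak-type estimate for the maximal function, localized by means of the same point.

Define
$$
Z(\lambda)=\sum_{Q\in\mathcal W_\lambda}\big(I(3Q)\,\lambda|Q|\big)^{1/2}.
$$
By (6.1), $I(U_\lambda)\lesssim Z(\lambda)$, and $Z(\lambda_0)\lesssim\lambda_0|U_{\lambda_0}|\le C$. It suffices to find $j_1=j_1(d,\alpha,\beta)$ such that $Z(2^{j_1}\lambda)\le\frac12Z(\lambda)$ for all $\lambda\ge\lambda_0$.

Fix a small $\theta$, and let $N$ be given by Proposition 5.4. Constants depending on $N$ are denoted by $C_N$. Fix $Q\in\mathcal W_\lambda$. Write $\lambda_j=2^j\lambda$, and let $\mathcal W^j$ be the family of cubes of $\mathcal W_{\lambda_j}$ contained in $Q$.

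By (6.1), these cubes have volume $\lesssim2^{-j}|Q|$. Hence, for $j\ge j_0(N)$, their ancestors $P'$ up to generation $N$ satisfy $\hat P'\subset3Q$. If $P\in\mathcal W^j$ is irregular, then (5.7) and (6.1) show that
$$
r_P\ \text{ is comparable to }\ 1/\lambda_j. \tag{6.2}
$$
Call $P\in\mathcal W^j$ *exceptional* if $P$ and its first $N$ ancestors are all irregular.

*Step 2: Exceptional cubes have small volume.* By (6.2), these cubes belong to boundedly many generations. Apply Proposition 5.4 and then (5.7) to their $N$-th ancestors. This gives
$$
\sum_{P\text{ exceptional}}\lambda_j|P|\lesssim\sum_{P\text{ exceptional}}r_P^{d-1}\lesssim\theta\,\mu(3Q)\lesssim\theta\lambda|Q|. \tag{6.3}
$$

*Step 3: The other cubes have small elastic energy.* If $P\in\mathcal W^j$ is not exceptional, let $P'$ be the smallest regular cube among $P$ and its first $N$ ancestors. There is $m_0=m_0(N)$ such that, for all $m\ge1$,
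$$
\hat P'\subset U_{\lambda_{j-m_0}},\qquad|U_{\lambda_{j+m}}\cap\hat P'|\le C_N2^{-m}|P'|,
$$
and the cubes $\hat P'$ have overlap at most $C_N$.

For $P'=P$, these statements follow from Step 1. Otherwise $P$ is irregular, and (6.2) holds. The inclusion then follows from (5.7). The volume bound follows from (3.3) and the weak-type estimate. The overlap is bounded because these cubes have comparable sizes.

Split the integral in (5.6) for $P'$ along $U_{\lambda_{j+m}}$, and apply Hölder's inequality to both parts. Summing over $P$ gives
$$
\sum_{P\text{ not exceptional}}I(3P)\le C_N\,I\big(3Q\cap U_{\lambda_{j-m_0}}\setminus U_{\lambda_{j+m}}\big)+C_N2^{-m(2/q-1)}I(3Q).
$$
Choose $m$ so that the last term is at most $\theta I(3Q)$. As $j$ varies, the sets in the first term overlap at most $m+m_0$ times. So there is $j_1$, independent of $Q$ and $\lambda$, such that for some $j\in[j_0,j_1]$,
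$$
\sum_{P\text{ not exceptional}}I(3P)\le2\theta I(3Q). \tag{6.4}
$$

*Step 4: Contraction.* Fix this $j$. For $P\in\mathcal W^j$, the Cauchy–Schwarz inequality and (6.1) give
$$
\sum_{R\in\mathcal W^{j_1},\,R\subset P}\big(I(3R)\lambda_{j_1}|R|\big)^{1/2}\lesssim\big(I(3P)\lambda_j|P|\big)^{1/2}.
$$
We also have $\sum_PI(3P)\lesssim I(3Q)$ and $\sum_P\lambda_j|P|\lesssim\lambda|Q|$. Apply Cauchy–Schwarz separately to the exceptional cubes, using (6.3), and to the others, using (6.4). We obtain
$$
\sum_{R\in\mathcal W^{j_1}}\big(I(3R)\lambda_{j_1}|R|\big)^{1/2}\lesssim\sqrt\theta\,\big(I(3Q)\lambda|Q|\big)^{1/2},
$$
with a constant independent of $N$. Choosing $\theta$ small and summing over $Q$ completes the proof. ∎

*Proof of Theorem 2.4.* Rescale so that $u-u_0$ is a quasiminimizer. Since $f^2\lesssim M\mu$ almost everywhere, Theorem 6.1 gives
$$
\int_\Omega f^{2+\eta}\,dx\lesssim\int_\Omega f^2(M\mu)^{\eta/2}\,dx\le C .
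$$
Take $p=2+\eta$. ∎

## 7. Stability of minimization problems

*Proof of Theorem 2.2.* In this section, constants may also depend on $\|\nabla u_0\|_\infty$ and $\operatorname{diam}\Omega$. We may assume that $\kappa$ is small.

Let $u$ be a minimizer for $M_1$, and let $v=u-u_0$. By rescaling, the results of Sections 5 and 6 apply to $v$ at scales below $\tau^{-2}$. For $i=1,2$, let $\mathcal E_i(\cdot,A)$ be the energy of the material $M_i$ in a set $A$. We modify $u$ cube by cube.

*Step 1: Choice of the cubes.* Let $N$ be given by Proposition 5.4 for $\theta=\frac12$. Choose $\delta\in2^{-N\mathbb N}$ comparable to $\kappa^{1/(2d+4)}$. Set
$$
\lambda=\delta^{-1/2},\qquad t=\delta^b,
$$
where $b\in(0,\frac14]$ will be fixed at the end. Let $L_Q=\overline Q\setminus(1-t)Q$ be the boundary layer of $Q$.

Consider the dyadic cubes with side in $[\delta^2,\delta]$ that meet $\Omega+B_1$. By averaging over translations, we can position the dyadic grid so that the union of their layers satisfies
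$$
\mu\Big(\bigcup L_Q\Big)\lesssim t|\log\delta|. \tag{7.1}
$$

Among the cubes of side $\delta$ that meet $\overline\Omega$, call $Q$ a *bulk cube* if $\mu(\hat Q)\le\lambda|Q|$. For the others, $\hat Q\subset U_{c\lambda}$ with a constant $c>0$. Subdivide each of these into its maximal regular dyadic subcubes of side at least $\delta^2$, called *surface cubes*, and *remaining cubes* of side $\delta^2$.

Theorem 6.1, applied in each generation, gives
$$
\sum_{Q\text{ surface}}I(\hat Q)\lesssim\delta^{\eta/2}|\log\delta|. \tag{7.2}
$$
By (5.7), there are at most $C\delta^{1-d}$ irregular cubes of side $\delta$. Iterating Proposition 5.4 gives
$$
\sum_{Q\text{ remaining}}r_Q^{d-1}\lesssim\delta^{1/N}. \tag{7.3}
$$
In each remaining cube we replace $u$ by $u_0$, at a cost of at most $Cr_Q^{d-1}$.

*Step 2: Bulk cubes.* Apply Theorem 3.1 to $u$ in $Q$, with the exponent $p$ of Theorem 2.4. This gives $\omega$ and $\tilde u\in W^{1,p}(Q;\mathbb R^d)$. Since $\mathcal H(J\cap Q)\le\lambda\delta^d=\delta^{1/2}\delta^{d-1}$,
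$$
|\omega|\lesssim\delta^{1/2}|Q|,\qquad|\omega|\lesssim\delta^{1+\frac1{2(d-1)}}\mathcal H(J\cap Q).
$$
Hölder's inequality and Theorem 2.4 yield
$$
\sum_{Q\text{ bulk}}\int_\omega|e(\tilde u)|^2\,dx\lesssim\delta^{\frac12-\frac1p}. \tag{7.4}
$$

Let $z$ be given by (B) for $\tilde u$. Let $\varphi$ be a cut-off function with $\varphi=1$ on $(1-t)Q$, support in $(1-\frac t2)Q$, and $|\nabla\varphi|\lesssim(t\delta)^{-1}$. By Fubini's theorem, there is a concentric cube $Q'$ between $(1-\frac t2)Q$ and $(1-\frac t4)Q$ such that the traces of $u$ and $\tilde u$ on $\partial Q'$ differ on a set of area $\lesssim|\omega|/(t\delta)$. Define
$$
u'=\tilde u+\varphi(z-\tilde u)\ \text{ in }Q',\qquad u'=u\ \text{ in }Q\setminus Q'.
$$
By convexity and Young's inequality, in $Q'$ we have
$$
\mathbb C_2[e(u')]\le(1+t)\big(\varphi\,\mathbb C_2[e(z)]+(1-\varphi)\mathbb C_2[e(\tilde u)]\big)+Ct^{-3}\delta^{-2}|z-\tilde u|^2 .
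$$
Our choice of $\delta$ ensures that $Q'\subset Q^\kappa$ and $Ct^{-3}\delta^{-2}\le\kappa^{-1}$. So (B) gives
$$
\mathcal E_2(u',Q)\le\mathcal E_1(u,Q)+C\Big(t\mu(Q)+\mu(L_Q)+\int_\omega|e(\tilde u)|^2\,dx+t^{-1}\delta^{\frac1{2(d-1)}}\mu(Q)\Big). \tag{7.5}
$$

*Step 3: Surface cubes.* Let $r=r_Q$. Proposition 5.2 provides $E$, $b_\pm$ and $\omega$ with
$$
\mathcal H\big((J\triangle\partial^*E)\cap Q\big)+\operatorname{Per}(\omega)+r^{-2}\int_{Q\setminus\omega}|v-b_E|^2\,dx\lesssim I(\hat Q). \tag{7.6}
$$
Let $F$ be given by (S) for $E$. Choose a concentric cube $Q'$ between $(1-t)Q$ and $(1-\frac{3t}4)Q$ such that
$$
\mathcal H\big(\partial Q'\cap(E\triangle F)\big)\lesssim(tr)^{-1}|(E\triangle F)\cap Q^\kappa| .
$$
Let $F'=F$ in $Q'$ and $F'=E$ elsewhere. Since $(tr)^{-1}\ll\kappa^{-1}$, condition (S) gives
$$
\operatorname{Per}_{g_2}(F';Q)\le(1+\kappa)\operatorname{Per}_{g_1}(E;Q)+\kappa+\beta\operatorname{Per}(E;Q\cap L_Q).
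$$

Take $\varphi\in C_c^\infty(Q)$ with $0\le\varphi\le1$, $\varphi=1$ on $(1-\frac t2)Q$, and $|\nabla\varphi|\lesssim(tr)^{-1}$. Define
$$
u'=u+\varphi(b_{F'}-v)\ \text{ in }Q\setminus\omega,\qquad u'=u_0\ \text{ in }Q\cap\omega .
$$
Note that $F'=E$ wherever $\nabla\varphi\ne0$. The jump set of $u'$ in $Q$ is contained in $\partial^*F'\cup\partial^*(\omega\cap Q)\cup(J\cap L_Q)$. By convexity of $Q$, $\operatorname{Per}(\omega\cap Q)\le\operatorname{Per}(\omega)$. Using (7.6), and including any new jump on $\partial Q$ in the left-hand side, we obtain
$$
\mathcal E_2(u',Q)\le\mathcal E_1(u,Q)+C\big(\kappa+\kappa\mu(Q)+\mu(L_Q)+t^{-2}I(\hat Q)\big). \tag{7.7}
$$

*Step 4: Conclusion.* The resulting function equals $u_0$ outside $\Omega'=\Omega+B_{2\sqrt d\,\delta}$, and $|\Omega'\setminus\Omega|\lesssim\delta$. There are at most $C\delta^{-2d}$ cubes, and their layers have bounded overlap up to the grid faces. The original crack on these faces is controlled by (7.1).

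Summing (7.5) and (7.7), and using (7.1)–(7.4), we find
$$
\mathbf m(M_2,\Omega')-\mathbf m(M_1,\Omega)\lesssim\delta+t|\log\delta|+\delta^{\frac12-\frac1p}+\frac{\delta^{\frac1{2(d-1)}}}t+\frac{\delta^{\eta/2}|\log\delta|}{t^2}+\delta^{1/N}+\kappa\delta^{-2d}.
$$
For $b=b(d,\alpha,\beta)$ small, the right-hand side is at most $C\kappa^\gamma$ for some $\gamma>0$. We may decrease $\gamma$ so that $2\sqrt d\,\delta\le\kappa^\gamma$. Finally, directly from (2.2),
$$
\mathbf m(M,\Omega_2)\le\mathbf m(M,\Omega_1)+C|\Omega_2\setminus\Omega_1|\qquad\text{whenever }\Omega_1\subset\Omega_2. \tag{7.8}
$$
This proves the theorem. ∎

## 8. Periodic homogenization

It remains to verify Definition 2.1 for periodic materials. The bulk part is the classical corrector argument with smoothing; see [22]. The surface part uses the convex cell problem of [11] and its dual.

**Lemma 8.1.** *For small $\varepsilon$ and $\kappa=C\varepsilon^{1/8}$, with $C=C(d,\alpha,\beta)$, we have $M_{\rm hom}\succeq_\kappa M_\varepsilon$ and $M_\varepsilon\succeq_\kappa M_{\rm hom}$.*

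*Proof.* Let $\ell=c\kappa^2$ with $c$ small. A subscript $\ell$ denotes convolution with a radial mollifier supported in $B_\ell$. Fix a cube $Q$ with $r_Q\le1$.

*Step 1: Condition (B).* Let $\chi(y)\xi$ be the corrector of mean zero, and let $\mathcal N(y)\xi=\xi+e(\chi\xi)(y)$.

For $h\in L^2$, on each $\varepsilon$-cell the quantity $|h_\ell|+\ell|\nabla h_\ell|$ is bounded by a constant times the $L^2$-mean of $h$ on a ball of radius $2\ell$. Freezing $h_\ell$ on the cells and using Jensen's inequality gives
$$
\int\mathbb C(\tfrac x\varepsilon)\big[\mathcal N(\tfrac x\varepsilon)h_\ell\big]\,dx\le\Big(1+C\frac\varepsilon\ell\Big)\int\mathbb C_{\rm hom}[h]\,dx. \tag{8.1}
$$
The Korn–Poincaré inequality on balls gives $\|u-u_\ell\|_{L^2(Q^\kappa)}\lesssim\ell\|e(u)\|_{L^2(Q)}$.

To prove (B) for $M_{\rm hom}\succeq_\kappa M_\varepsilon$, take $h=e(u)\chi_Q$ and $z=u_\ell+\varepsilon\chi(\frac x\varepsilon)h_\ell$. In $L^2(Q^\kappa)$, the strain $e(z)$ differs from $\mathcal N(\frac x\varepsilon)h_\ell$ by at most $C\frac\varepsilon\ell\|h\|_{L^2}$. So (8.1) gives (B).

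For the converse, take $z=u_\ell$ and $h=e(z)\chi_{Q^\kappa}$. Then
$$
\int\mathbb C_{\rm hom}[h]\,dx=\int_Q\mathbb C_{\rm hom}h_\ell:e(u)\,dx .
$$
Each row of $(\mathbb C\mathcal N-\mathbb C_{\rm hom})\xi$ is periodic, divergence-free and of mean zero. It is therefore the divergence of a skew-symmetric matrix field in $H^1_{\rm per}$. Subtract a rigid motion from $u$, integrate by parts, and use Korn's inequality in $Q$. This shows that replacing $\mathbb C_{\rm hom}$ by $(\mathbb C\mathcal N)(\frac x\varepsilon)$ in the last integral produces an error of at most $C\frac\varepsilon\ell\|h\|_{L^2}\|e(u)\|_{L^2(Q)}$.

By the Cauchy–Schwarz inequality and (8.1),
$$
\int\mathbb C_{\rm hom}[h]\,dx\le\Big(1+C\frac\varepsilon\ell\Big)\int_Q\mathbb C(\tfrac x\varepsilon)[e(u)]\,dx ,
$$
and (B) follows.

*Step 2: Condition (S) for $M_{\rm hom}\succeq_\kappa M_\varepsilon$.* By the coarea formula, it suffices in both directions to prove (S) with a smooth function in place of $\chi_F$. The set $F$ is then a suitable superlevel set.

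Let $\phi=(\chi_E)_\ell$. Then $|\nabla\phi|\lesssim\ell^{-1}$, $|\nabla^2\phi|\lesssim\ell^{-2}$, and $\|\phi-\chi_E\|_{L^1(Q^\kappa)}\lesssim\ell\operatorname{Per}(E;Q)$.

Let $(\varphi_i)$ be a partition of unity on $Q^\kappa$ of mesh $s=\sqrt{\varepsilon\ell}$. Let $\xi_i$ be a value of $\nabla\phi$ on the support of $\varphi_i$. Let $\psi_i$ have mean zero and be optimal up to $\varepsilon$ in the definition of $g_{\rm hom}(\xi_i)$. Then $\|\psi_i\|_{W^{1,1}(Y)}\lesssim1/\ell$. Set
$$
\tilde\phi=\phi+\varepsilon\sum_i\varphi_i\,\psi_i(\tfrac x\varepsilon).
$$
Using the convexity of $g$, averaging over the $\varepsilon$-cells, and applying Jensen's inequality, we get
$$
\int_{Q^\kappa}g(\tfrac x\varepsilon,\nabla\tilde\phi)\,dx\le\operatorname{Per}_{g_{\rm hom}}(E;Q)+C\Big(\frac s{\ell^2}+\frac\varepsilon{s\ell}\Big).
$$
Moreover, $\|\tilde\phi-\phi\|_{L^1(Q^\kappa)}\lesssim\varepsilon/\ell$. With our choice of $\kappa$ and $\ell$, this yields (S).

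*Step 3: Condition (S) for $M_\varepsilon\succeq_\kappa M_{\rm hom}$.* By the Hahn–Banach theorem, for each $\xi$ there is a periodic divergence-free field $S_\xi$ such that $S_\xi(y)\cdot\nu\le g(y,\nu)$ for a.e. $y$ and all $\nu$, and whose mean $p_\xi$ satisfies $p_\xi\cdot\xi=g_{\rm hom}(\xi)$.

Partition $Q^\kappa$ into finitely many Borel sets $A_i$ on which $\nabla\phi$ is within $\varepsilon$ of a constant $\xi_i$, and let $\varphi_i=(\chi_{A_i})_\ell$. Then
$$
\int_{Q^\kappa}g_{\rm hom}(\nabla\phi)\,dx\le-\int_E\sum_i\nabla\varphi_i\cdot p_{\xi_i}\,dx+C\varepsilon .
$$
The field $S=\sum_i\varphi_iS_{\xi_i}(\frac x\varepsilon)$ is compactly supported in $Q$, has bounded divergence, and satisfies $S\cdot\nu\le g(\frac x\varepsilon,\nu)$. Strict approximation of $\chi_E$ and Reshetnyak's continuity theorem give
$$
-\int_E\operatorname{div}S\,dx\le\operatorname{Per}_{g(\cdot/\varepsilon,\cdot)}(E;Q).
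$$
The function $\sum_i\nabla\varphi_i\cdot(S_{\xi_i}(\frac x\varepsilon)-p_{\xi_i})$ is bounded by $C/\ell$, and its mean on each $\varepsilon$-cell is at most $C\varepsilon/\ell^2$ in absolute value. By the Poincaré inequality for $\chi_E$ on the cells, its integral over $E$ is bounded in absolute value by
$$
C\frac\varepsilon\ell\operatorname{Per}(E;Q)+C\frac\varepsilon{\ell^2}.
$$
Combining these estimates proves (S) with the function $\phi$. ∎

*Proof of Corollary 2.3.* We may assume that $\varepsilon$ is small and $0\in\Omega$.

If $u_0+v$ is admissible for $\Omega$, then $u_0+tv(\cdot/t)$ is admissible for $t\Omega$, and conversely. Since $M_{\rm hom}$ has constant coefficients and $e(u_0)$ is Lipschitz,
$$
|\mathbf m(M_{\rm hom},t\Omega)-\mathbf m(M_{\rm hom},\Omega)|\le C|t-1|\qquad\text{for }t\in[\tfrac12,2]. \tag{8.2}
$$

Let $s=\kappa^\gamma$, with $\kappa$ from Lemma 8.1 and $\gamma$ from Theorem 2.2. By convexity, $\Omega+B_s\subset(1+Cs)\Omega$ and $(1-Cs)\Omega+B_s\subset\Omega$. Using (8.2), (7.8) and Theorem 2.2, we obtain
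$$
\mathbf m(M_{\rm hom},\Omega)\le\mathbf m(M_{\rm hom},\Omega+B_s)+Cs\le\mathbf m(M_\varepsilon,\Omega)+Cs,
$$
$$
\mathbf m(M_\varepsilon,\Omega)\le\mathbf m\big(M_{\rm hom},(1-Cs)\Omega\big)+Cs\le\mathbf m(M_{\rm hom},\Omega)+Cs .
$$
Since $s=C\varepsilon^{\gamma/8}$, the corollary follows. ∎
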